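\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{The subgraphs of common hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $r$-uniform hypergraph is \emph{$k$-common} if, among all $k$-colorings of a large complete $r$-uniform hypergraph, the random one asymptotically has the fewest monochromatic copies of it. For all $r$ and $k$ we characterize the subgraphs of $k$-common hypergraphs by a family of inequalities of Cauchy--Schwarz type. Each such subgraph is an induced subgraph of a connected $k$-common hypergraph, and in each minimal obstruction every two vertices lie in an edge. It follows that in every uniformity there are connected $k$-common hypergraphs of every chromatic number $\ell\ge2$, although almost no hypergraph is $k$-common. For $r\ge3$, the hypergraph of $r$-cliques of a graph lies in a $k$-common hypergraph exactly when the graph is $K_{r+1}$-free.
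\end{abstract}

\maketitle

\section{Introduction}

Which configurations are hardest to avoid by any means other than coloring at random? A graph $H$ is \emph{common} if no two-coloring of a large complete graph has asymptotically fewer monochromatic copies of $H$ than a random one. The same definition applies to $k$ colors and to $r$-uniform hypergraphs ($r$-graphs).

The triangle is common by Goodman's theorem~\cite{Go}. Erd\H os~\cite{Er} expected the same of all cliques, and Burr and Rosta~\cite{BR} of all graphs. Counterexamples were found by Sidorenko~\cite{Si} and Thomason~\cite{Th}. Jagger, \v S\v tov\'\i\v cek and Thomason~\cite{JST} then showed that a single copy of $K_4$ prevents a graph from being common, and Cummings and Young~\cite{CY} showed that a triangle does so for three colors.

In the other direction, Hatami, Hladk\'y, Kr\'al', Norine and Razborov~\cite{HHKNR} proved that the $5$-wheel is common, and asked whether common graphs can have large chromatic number. Kr\'al', Volec and Wei~\cite{KVW} answered this by placing graphs of large girth inside connected $k$-common graphs; see also~\cite{KNNVW,KL}. These results raise the question of which graphs are subgraphs of common graphs. Behague, Morrison and Noel~\cite[Conjecture 7.1]{BMN} conjectured that the answer is the $K_4$-free ones.

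Our concern is the same question for hypergraphs. Here some of the usual tools are missing. Sidorenko's inequality already fails for the loose triangle~\cite{CLS}, and quasirandomness comes in several inequivalent strengths. We know of no earlier construction of common $r$-graphs with large chromatic number for $r\ge3$.

We will prove in Theorem~\ref{thm:main} that, for all $r$ and $k$, an $r$-graph lies in a $k$-common $r$-graph if and only if it lies in a \emph{tame} one. Tameness is a condition on signed densities of subgraphs, and makes no reference to colorings. Call an $r$-graph \emph{covering} if every two of its vertices lie in a common edge. In Section~\ref{sec:cons} we deduce the following.
\begin{itemize}
\item An $r$-graph that has no covering subgraph with a positive even number of edges is an induced subgraph of a connected common $r$-graph. For $k\ge3$ colors it suffices to have no covering subgraph with two or more edges. In particular, all chromatic numbers $\ell\ge2$ occur.
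\item No $k$-common $r$-graph has a covering subgraph with four edges. This is an analogue for $r\ge3$ of the theorem of~\cite{JST}.
\item For $r\geq 3$ these two statements give an exact answer for clique hypergraphs. Among linear $r$-graphs there are only finitely many minimal obstructions.
\item The class of subgraphs of $k$-common $r$-graphs is the same for all $k\ge3$.
\end{itemize}
The arguments also apply when $r=2$, where they give the condition conjectured in~\cite{BMN}. Covering graphs are cliques, and every clique with an even number of edges is an obstruction. For $r=3$, on the other hand, there are covering hypergraphs with an even number of edges that are not obstructions.

The proof treats colorings near to and far from the random one separately, and uses a large complete partite subgraph for the latter. This plan comes from~\cite{KNNVW,KVW}. Our estimates near the random coloring are in the spirit of Lov\'asz~\cite{Lo}, and our obstructions adapt the perturbations and quadratic forms of~\cite{Th,JST,CHL}. Two further ingredients make the argument work in every uniformity: a weighted family of doubled stars that absorbs all error terms, and a compactness argument with hypergraph limits.

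\section{Preliminaries}

Fix integers $r,k\ge2$, and write $[n]=\{1,\dots,n\}$. An $r$-graph $H$ has vertex set $V(H)$ and $e(H)$ edges. Whenever we sum over the subgraphs $F$ of $H$, or call such a subgraph covering, $F$ is a nonempty set of edges and $V(F)$ is their union. An \emph{induced matching} of $F$ is a set of disjoint edges whose union contains no other edge of $F$. The chromatic number is the least number of colors in a vertex coloring with no monochromatic edge. Let $B_n$ be the complete $r$-partite $r$-graph with parts of size $n$.

We denote by $t(H;G)$ the probability that a random map $V(H)\to V(G)$ sends edges to edges. A \emph{coloring} is a partition $G_1,\dots,G_k$ of the edges of the complete $r$-graph on $[N]$.

\begin{definition}
An $r$-graph $H$ is \emph{$k$-common} if every sequence of colorings with $N\to\infty$ satisfies
\[
\liminf \sum_{c=1}^k t(H;G_c)\ge k^{1-e(H)}.
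\]
It is \emph{strictly} $k$-common if, in addition, the sum tends to $k^{1-e(H)}$ only when $t(F;G_c)\to k^{-e(F)}$ for all $r$-graphs $F$ and all $c$.
\end{definition}

\subsection{Kernels}
A \emph{kernel} is a symmetric function $U\colon X^r\to\mathbb R$ on a finite probability space $X$. We write $\|\cdot\|$ for the $L^2$-norm. Put $t(H,U)=\E\prod_{e\in E(H)}U(x_e)$, where the $x_v$, $v\in V(H)$, are independent points of $X$. Then
\[
t(H,1+U)=1+\sum_{F\subseteq H}t(F,U).
\]

A coloring defines kernels $W_1,\dots,W_k$ on $[N]$ with sum $1$: take the indicator of $G_c$, with value $1/k$ on tuples that have a repeated entry. They satisfy $t(H,W_c)=t(H;G_c)+O(1/N)$. Conversely, any nonnegative kernels with sum $1$ can be used as probabilities for a random coloring. Hence, if $H$ is $k$-common, all such kernels satisfy
\begin{equation}\label{eq:kernelcommon}
\sum_c t(H,W_c)\ge k^{1-e(H)}.
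\end{equation}

A \emph{star} of $G$ is a nonempty set $S$ of edges together with a \emph{center} $v$ that lies in all of them. Its \emph{double} $D_S$ is obtained from $S$ by adding a twin of $v$. Define
\[
g_S=\E_{x_v}\prod_{e\in S}U(x_e),\qquad \gamma_S(U)=\|g_S\|^2=t(D_S,U),\qquad \Gamma_G(U)=\sum_S\gamma_S(U),
\]
where the sum is over all stars of $G$. Let $S_0$ be the complete $r$-partite star with parts of sizes $1,2,\dots,2$, so that $D_{S_0}=B_2$.

\begin{definition}
A subgraph $F$ is \emph{relevant} if $k=2$ and $e(F)$ is even, or if $k\ge3$ and $e(F)\ge2$. An $r$-graph $G$ is \emph{tame} if there is a constant $C$ such that
\[
|t(F,U)|\le C\,\Gamma_G(U)
\]
for every relevant $F\subseteq G$ and every kernel $U$ with $|U|\le1$.
\end{definition}

\begin{lemma}\label{lem:cs}
Let $|U|\le1$, and let $F$ be a subgraph of $G$.
\begin{enumerate}
\item[(a)] If $e(F)\ge2$, then $t(F,U)^2\le\gamma_S(U)$ for some star $S\subsetneq F$.
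\item[(b)] If $F$ is not covering, then $|t(F,U)|\le\Gamma_G(U)$.
\item[(c)] If $F$ has an induced matching of size $m$, then $|t(F,U)|\le t(B_2,U)^{m/2^r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a vertex $v$ that is not in all edges of $F$, and let $S$ consist of the edges at $v$. Integrating $x_v$ first gives $|t(F,U)|\le\E|g_S|\le\|g_S\|$.

For (b), take two vertices that lie in no common edge, and let $S,T$ be their stars in $F$. Integrating both gives $|t(F,U)|\le\E|g_Sg_T|\le\|g_S\|\|g_T\|$.

For (c), fix the variables outside the matching. Split the others into $r$ groups, each with one vertex from every matching edge. Every other edge of $F$ misses one of the groups. By the Gowers--Cauchy--Schwarz inequality~\cite{Gow}, the conditional expectation is at most $t(B_2,U^{\otimes m})^{1/2^r}=t(B_2,U)^{m/2^r}$ in absolute value.
\end{proof}

By scaling, these bounds hold up to a constant factor when $|U|\le2k$.

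\subsection{Limits}
We use the following form of the Aldous--Hoover representation theorem; see \cite[Chapter 7]{Ka}, \cite{Au} and~\cite{ES}. For a finite set $V$, a \emph{configuration} on $V$ assigns a number $x_\sigma\in[0,1]$ to each nonempty $\sigma\subseteq V$ with $|\sigma|<r$. Its restriction to an $r$-set $e$ is denoted by $x_{(e)}$.

\begin{theorem}\label{thm:limit}
Every sequence of colorings with $N\to\infty$ has a subsequence with the following property. There are measurable functions $\Omega_1,\dots,\Omega_k\ge0$ of a configuration on $[r]$, invariant under permutations of $[r]$ and with sum $1$, such that for all $F$ and $c$,
\[
t(F;G_c)\longrightarrow t(F,\Omega_c):=\int\prod_{e\in E(F)}\Omega_c(x_{(e)})\,dx .
\]
\end{theorem}

\section{Main result}

\begin{theorem}\label{thm:main}
For every $r$-graph $H_0$ the following are equivalent.
\begin{enumerate}
\item[(i)] $H_0$ is a subgraph of a $k$-common $r$-graph.
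\item[(ii)] $H_0$ is a subgraph of a tame $r$-graph.
\item[(iii)] $H_0$ is an induced subgraph of a connected strictly $k$-common $r$-graph.
\end{enumerate}
\end{theorem}

Clearly (iii) implies (i). The next lemma shows that (i) implies (ii), and the rest of the section shows that (ii) implies (iii).

\begin{lemma}\label{lem:nec}
Every $k$-common $r$-graph $H$ is tame.
\end{lemma}

\begin{proof}
Let $\alpha=(1,-1)$ if $k=2$, and $\alpha=(2,-1,-1,0,\dots,0)$ otherwise. Put $b_j=\sum_c\alpha_c^j$. Then $b_{e(F)}>0$ for relevant $F$, and $b_{e(F)}=0$ for all other $F$. For a kernel $V$ with $|V|\le1/2$, applying \eqref{eq:kernelcommon} to $W_c=(1+\alpha_cV)/k$ gives
\begin{equation}\label{eq:pos}
\sum_{F'\subseteq H\text{ relevant}}b_{e(F')}\,t(F',V)\ge0 .
\end{equation}

We prove $|t(F,U)|=O(\Gamma_H(U))$ for relevant $F$ by induction on $e(F)$. By Lemma~\ref{lem:cs}(b) we may assume that $F$ is covering. Let $T_\pm$ be the kernel on the uniform space $V(F)$ that equals $\pm1/2$ on one chosen edge of $F$, equals $1/2$ on the other edges, and vanishes elsewhere. Apply \eqref{eq:pos} to $V=U\otimes T_\pm$, for which $t(F',V)=t(F',U)\,t(F',T_\pm)$.

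The terms with $F'$ not covering are $O(\Gamma_H(U))$. If $F'$ is covering, every homomorphism $F'\to F$ is injective. So $t(F',T_\pm)=0$ unless $F'$ is isomorphic to a subgraph of $F$. The terms with $e(F')<e(F)$ are $O(\Gamma_H(U))$ by induction. The terms with $F'\cong F$ add up to $\pm a\,t(F,U)$, where $a>0$ does not depend on $U$. Using both signs completes the induction.
\end{proof}

\subsection{The construction}
Let $G$ be a tame $r$-graph containing $H_0$. We add disjoint copies of $H_0$ and $S_0$ to $G$. This preserves tameness by Lemma~\ref{lem:cs}(b), because covering subgraphs are connected and $S_0$ has none with two or more edges. From now on $\Gamma=\Gamma_G(U)$; note that $\Gamma\ge t(B_2,U)$.

A kernel is \emph{normalized} if $\E U=0$ and $-1\le U\le2k-1$. An \emph{odd form} is a linear combination $A(U)=\sum_Fa_Ft(F,U)$ over the subgraphs $F\subseteq G$ that are not relevant and have at least two edges. Thus $A=0$ if $k\ge3$, while for $k=2$ only odd $e(F)$ occur. By Lemma~\ref{lem:cs}(a), $A(U)=O(\sqrt\Gamma)$ for normalized $U$.

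\begin{lemma}\label{lem:pieces}
There are an odd form $A$, a number $\delta_1>0$, and a list $Q_1,\dots,Q_m$ consisting of the components of $G$ and of doubles of stars of $G$, such that every normalized $U$ with $\Gamma\le\delta_1$ satisfies
\[
\sum_{i=1}^m\log t(Q_i,1+U)\ge A(U)+\Gamma .
\]
\end{lemma}

\begin{proof}
Let $\varepsilon=1/L$ for an integer $L\ge2k$, and put
\[
\Gamma_\varepsilon=\Gamma_G(\varepsilon U)=\sum_S\varepsilon^{2|S|}\gamma_S(U).
\]
Until $\varepsilon$ is fixed, implied constants do not depend on it. Tameness applied to $\varepsilon U$ and Lemma~\ref{lem:cs}(a) give
\begin{equation}\label{eq:scaled}
t(F,U)=O(\varepsilon^{-e(F)}\Gamma_\varepsilon)\ \text{ if $F$ is relevant},\qquad
t(F,U)^2=O(\varepsilon^{2-2e(F)}\Gamma_\varepsilon)\ \text{ if }e(F)\ge2 .
\end{equation}
Single edges have density $\E U=0$.

Fix a star $S$. Put $R=\varepsilon^{2-2|S|}\Gamma_\varepsilon$ and $h=\sum_{\emptyset\ne T\subseteq S}g_T$, where each $T$ has the same center as $S$. Then
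\[
t(D_S,1+U)=\|1+h\|^2=1+z,\qquad z=2\,\E h+\|h\|^2 .
\]
We have $\E h=\sum_Tt(T,U)$, and $|T|\le2|S|-2$ whenever $|T|\ge2$. So \eqref{eq:scaled} gives $\E h=A_S(U)+O(R)$ for an odd form $A_S$, and $(\E h)^2=O(R)$. Since $\gamma_T\le R$ for $T\subsetneq S$, we also have $\|h\|^2\ge\gamma_S/2-O(R)$.

If $\delta_1$ is small, then $|z|\le1/2$ and $z^2\le O(R)+\|h\|^2/2$. From $\log(1+z)\ge z-z^2$ we obtain
\[
\log t(D_S,1+U)\ge2A_S(U)+\gamma_S/4-O(R).
\]
Multiply by $\varepsilon^{2|S|}$ and sum over $S$. The errors add up to $O(\varepsilon^2\Gamma_\varepsilon)$. So we can fix $\varepsilon$ such that
\[
\sum_S\varepsilon^{2|S|}\log t(D_S,1+U)\ge2\sum_S\varepsilon^{2|S|}A_S(U)+\Gamma_\varepsilon/8 .
\]

Finally, $t(G,1+U)=1+A_G(U)+O(\Gamma)$ for an odd form $A_G$. Hence, for small $\delta_1$, we have $\log t(G,1+U)\ge A_G(U)-O(\Gamma)$. As $\Gamma_\varepsilon\ge\varepsilon^{2e(G)}\Gamma$, it suffices to take the components of $G$ and $M\varepsilon^{2|S|}$ copies of each $D_S$, where $M$ is a large multiple of $L^{2e(G)}$.
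\end{proof}

Take disjoint copies of $Q_1,\dots,Q_m$ and choose a \emph{root} in each. In a double, the root must not be one of the two centers. Add a new vertex, the \emph{hub}, and for each $i$ add an edge consisting of the hub, the root of $Q_i$ and $r-2$ new vertices. Call the result $J$. Let $H_n$ be obtained by identifying the hub of $J$ with a vertex in the first part of a disjoint copy of $B_n$. Then $H_n$ is connected and contains $H_0$ as an induced subgraph. We show that $H_n$ is strictly $k$-common for large $n$.

\subsection{Colorings near the random one}
In this subsection no implied constant depends on $n$.

\begin{lemma}\label{lem:local}
There is $\delta_2>0$ such that, for all large $n$, every normalized $U$ with $\Gamma\le\delta_2$ satisfies
\[
\log t(H_n,1+U)\ge A(U)+\Gamma/2 .
\]
\end{lemma}

\begin{proof}
Let $P(x,y)$ be the average of $U(x,y,\cdot)$ over the remaining arguments. Put $d(x)=\E_yP(x,y)$ and $\sigma=\|d\|$. Then $\E d=0$. The function $d$ is a conditional expectation of $g_S$ for a one-edge star $S$, so $\sigma\le\sqrt\Gamma$. The operator norm of $P$ is at most $\Gamma^{1/4}$. Indeed, for $r\ge3$ the function $P$ is also a conditional expectation of this $g_S$, and for $r=2$ the fourth power of the norm is at most $t(B_2,U)$.

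\emph{The density of $J$.} Let $h_i(y)$ be the density of $Q_i$ in $1+U$ with the root fixed at $y$, and let $t_i=\E h_i$. Every $F\subseteq Q_i$ has a vertex other than the root whose edges in $F$ form a copy of a star of $G$. (In a double, take a center.) Integrating this vertex first gives $\|h_i-1\|=O(\sqrt\Gamma)$. Therefore $a_i=h_i/t_i-1$ satisfies $\E a_i=0$ and $\|a_i\|=O(\sqrt\Gamma)$. The density of $J$ with the hub fixed at $x$ is
\[
f(x)=\prod_{i=1}^mt_i\,(1+u_i(x)),\qquad u_i=d+Pa_i .
\]
Here $\E u_i=\langle d,a_i\rangle=O(\sigma\sqrt\Gamma)$ and $\|u_i\|\le\sigma+O(\Gamma^{3/4})$. Also $|Pa_i|\le2k\|a_i\|\le1/4$ everywhere, if $\delta_2$ is small.

Let $Y=\{d\ge-1/2\}$, so that $\Pr(X\setminus Y)\le4\sigma^2$. Define the probability density
\[
\xi=(1+d)1_Y/Z,\qquad Z=\E[(1+d)1_Y]\in[1-2\sigma^2,1],
\]
and write $\E_\xi$ for the corresponding expectation. Then $\xi=O(1)$ and $\|\xi-1\|=O(\sigma)$. On $Y$ we have $u_i\ge-3/4$, and hence $\log(1+u_i)\ge u_i-2u_i^2$. It follows that $\E_\xi\log(1+u_i)\ge-O(\sigma\sqrt\Gamma+\Gamma^{3/2})$. With Lemma~\ref{lem:pieces}, for small $\delta_2$ this gives
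\begin{equation}\label{eq:logf}
\E_\xi\log f\ge A(U)+\Gamma/2-O(\sigma^2).
\end{equation}

\emph{The contribution of $B_n$.} Put $q=n^{r-1}$. Let $\mathbf y$ denote the variables of the last $r-1$ parts of $B_n$. Let $\varphi_{\mathbf y}(x)$ be the product of $1+U$ over the $q$ edges at a vertex $x$ of the first part. Jensen's inequality, applied to one part at a time, gives $\E_{\mathbf y}\varphi_{\mathbf y}(x)\ge(1+d(x))^q$. By the inequalities of H\"older and Jensen,
\begin{align*}
t(H_n,1+U)&=\E_{\mathbf y}\big[\E_x(f\varphi_{\mathbf y})\,(\E_x\varphi_{\mathbf y})^{n-1}\big]\\
&\ge\E_{\mathbf y}\big(\E_xf^{1/n}\varphi_{\mathbf y}\big)^n\ge\big(\E f^{1/n}(1+d)^q\big)^n .
\end{align*}
Another application of Jensen's inequality, now with respect to $\xi$, yields
\[
\log t(H_n,1+U)\ge\E_\xi\log f+n\big((q-1)\E_\xi\log(1+d)+\log Z\big).
\]
The function $(1+d)\log(1+d)$ is nonpositive outside $Y$, and is at least $d+d^2/(4k)$ everywhere. So $\E_\xi\log(1+d)\ge\sigma^2/(4k)$. Moreover $\log Z\ge-4\sigma^2$. For large $n$, the last term of the display therefore absorbs the error in \eqref{eq:logf}.
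\end{proof}

Given a coloring, put $p_c=\E W_c$ and, when $p_c>0$, $U_c=W_c/p_c-1$. Let $\delta=\min(\delta_2,1/24)$. Call the coloring \emph{near} if $|kp_c-1|\le\delta$ and $\Gamma_G(U_c)\le\delta$ for all $c$, and \emph{far} otherwise. In a near coloring every $U_c$ is normalized.

\begin{lemma}\label{lem:near}
Let $n$ be large and $e=e(H_n)$. Every near coloring satisfies $\sum_ct(H_n,W_c)\ge k^{1-e}$. If the sum tends to $k^{1-e}$ along a sequence of near colorings, then $p_c\to1/k$ and $\Gamma_G(U_c)\to0$ for all $c$.
\end{lemma}

\begin{proof}
If $k\ge3$, then $A=0$, and Lemma~\ref{lem:local} gives $t(H_n,W_c)\ge p_c^e\exp(\Gamma_G(U_c)/2)$. Both claims follow from the strict convexity of $p^e$.

Let $k=2$. Put $\mu=2p_1-1$ and $\Gamma=\Gamma_G(U_1)$. Then $U_2=-\theta U_1$, where $\theta=(1+\mu)/(1-\mu)$. Since only odd $e(F)$ occur in $A$,
\[
A(U_1)+A(U_2)=\sum_Fa_F(1-\theta^{e(F)})\,t(F,U_1)=O(|\mu|\sqrt\Gamma).
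\]
By Lemma~\ref{lem:local}, $2^et(H_n,W_c)\ge\exp(\ell_c)$, where
\[
\ell_1=e\log(1+\mu)+A(U_1)+\Gamma/2,\qquad \ell_2=e\log(1-\mu)+A(U_2).
\]
Write $s=(\ell_1+\ell_2)/2$ and $\tau=(\ell_1-\ell_2)/2$. For a constant $C$ and all large $n$,
\[
s\ge\Gamma/4-e\mu^2-C|\mu|\sqrt\Gamma\ge\Gamma/8-2e\mu^2,\qquad|\tau|\ge e|\mu|-C\sqrt\Gamma .
\]
If $e|\mu|\le2C\sqrt\Gamma$, then $3e\mu^2\le12C^2\Gamma/e\le\Gamma/16$. Otherwise $|\tau|\ge e|\mu|/2$, and
\[
\log\cosh\tau\ge\tfrac14\min(\tau^2,|\tau|)\ge3e\mu^2,
\]
because $e\ge48$ and $|\mu|\le1/24$. In both cases
\[
2^e\big(t(H_n,W_1)+t(H_n,W_2)\big)\ge2\exp(s)\cosh\tau\ge2\exp(\Gamma/16+e\mu^2).
\]
As $\Gamma_G(U_2)=O(\Gamma)$, this proves both claims.
\end{proof}

\subsection{Colorings far from the random one}
Let $B_n^*$ be obtained from $B_n$ by attaching a copy of $J$, by its hub, at every vertex of the first part. Then $H_n\subseteq B_n^*$. For every kernel with $0\le W\le1$,
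\begin{equation}\label{eq:mono}
t(B_n^*,W)^{1/n^r}\ge t(B_j^*,W)^{1/j^r}\qquad(n\ge j).
\end{equation}
To see this, enlarge the parts one at a time. At each step the two densities have the form $\E[\Phi\psi^j]$ and $\E[\Phi\psi^n]$, with $0\le\Phi\le1$ and $\psi\ge0$. By Jensen's inequality, $\E[\Phi\psi^n]\ge(\E[\Phi\psi^j])^{n/j}$.

\begin{lemma}\label{lem:limit}
Let $\Omega_1,\dots,\Omega_k$ be as in Theorem~\ref{thm:limit}, and not all equal to $1/k$ almost everywhere. Then $t(B_j^*,\Omega_c)>k^{-j^r}$ for some $c$ and $j$.
\end{lemma}

\begin{proof}
Let $f_c(x)$ be the density of $J$ in $\Omega_c$ with the variable of the hub fixed at $x$. We claim that, for some $c$, the configurations on $[r]$ with
\begin{equation}\label{eq:good}
\Omega_c>1/k\quad\text{and}\quad f_c(x_{\{1\}})>0
\end{equation}
have positive measure. This is clear if every $f_c$ is positive almost everywhere. So suppose that $f_{c_0}$ vanishes on a set $Y$ of positive measure.

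The \emph{pattern} of an $r$-set $e$ in a configuration is $\{c:\Omega_c(x_{(e)})\ge k^{-3}\}$. Identify $V(J)$ with $[v]$, the hub being $1$. Apply Ramsey's theorem to the patterns in a random configuration on a large set, with all vertex variables in $Y$. We obtain a pattern $\Pi$ and a set $\mathcal E$ of configurations on $[v]$, of positive measure, in which all vertex variables lie in $Y$ and all $r$-sets have pattern $\Pi$.

For $c\in\Pi$, the integrand that defines $f_c$ is positive on $\mathcal E$. By Fubini's theorem, $f_c(x_{\{1\}})>0$ almost everywhere on $\mathcal E$. Hence $c_0\notin\Pi$, and so $|\Pi|\le k-1$. On $\mathcal E$ we have $\sum_{c\in\Pi}\Omega_c(x_{([r])})>1-k^{-2}$. One of these terms therefore exceeds $(1-k^{-2})/(k-1)>1/k$. This proves the claim.

By \eqref{eq:good} and the Lebesgue density theorem, there are $\eta>0$, $\beta>1/k$ and sets $I_\sigma\subseteq[0,1]$ of measure at least $\eta$, indexed by the nonempty proper subsets $\sigma$ of $[r]$, with two properties: $f_c\ge\eta$ on $I_{\{1\}}$, and the average of $\Omega_c$ over $\prod_\sigma I_\sigma$ is at least $\beta$.

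In the integral for $t(B_j^*,\Omega_c)$, first integrate out the copies of $J$. At most $2^rj^{r-1}$ variables remain. Each is indexed by a subset of an edge of $B_j$; if this subset meets the parts listed in $\sigma$, restrict the variable to $I_\sigma$. Given the variables that avoid one part, the blocks of variables belonging to the vertices of that part are independent and identically distributed. So Jensen's inequality can again be applied to one part at a time, and gives
\[
t(B_j^*,\Omega_c)\ge\eta^{\,j+2^rj^{r-1}}\beta^{\,j^r}.
\]
This exceeds $k^{-j^r}$ when $j$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that there is $j$ such that every far coloring with $N\ge j$ has a color $c$ with
\begin{equation}\label{eq:far}
t(B_j^*,W_c)^{1/j^r}>(1+1/j)/k .
\end{equation}
If not, choose a counterexample for each $j$ and pass to a limit by Theorem~\ref{thm:limit}. By \eqref{eq:mono}, the limit satisfies $t(B_i^*,\Omega_c)\le k^{-i^r}$ for all $i$ and $c$. By Lemma~\ref{lem:limit}, every $\Omega_c$ equals $1/k$ almost everywhere. Then $p_c\to1/k$. Also $\Gamma_G(U_c)\to0$, since each $t(D_S,U_c)$ is a polynomial in $1/p_c$ and in densities of $W_c$. So the colorings are eventually near, a contradiction.

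Now fix $n\ge j$ so large that Lemma~\ref{lem:near} applies and $(1+1/j)^{n^r}\ge2k$. By \eqref{eq:mono} and \eqref{eq:far}, every far coloring with $N\ge j$ has a color with
\[
t(H_n,W_c)\ge t(B_n^*,W_c)\ge2k\cdot k^{-n^r}\ge2k^{1-e(H_n)}.
\]
Together with Lemma~\ref{lem:near}, this shows that $H_n$ is $k$-common.

A sequence that attains the bound eventually consists of near colorings. Thus $p_c\to1/k$ and $t(B_2,U_c)\to0$. By Lemma~\ref{lem:cs}(c) with $m=1$, we get $t(F,U_c)\to0$ for every $F$ with an edge. Hence $t(F;G_c)\to k^{-e(F)}$ for all $F$, and $H_n$ is strictly $k$-common.
\end{proof}

\section{Consequences}\label{sec:cons}

Call an $r$-graph \emph{admissible} if it satisfies the conditions of Theorem~\ref{thm:main}. Tameness is the same condition for all $k\ge3$, and therefore so is admissibility. Call a subgraph \emph{critical} if it is relevant and covering, and has no induced matching of size $2^r$.

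\begin{theorem}\label{thm:critical}
An $r$-graph $H_0$ is admissible if and only if all its critical subgraphs are admissible. In particular, it is admissible if it has no critical subgraph.
\end{theorem}

\begin{proof}
Necessity is clear. For sufficiency, choose a tame $G_F\supseteq F$ for each critical $F\subseteq H_0$. Let $G$ be the disjoint union of $H_0$, $S_0$ and all the $G_F$. We check that $G$ is tame.

Relevant subgraphs that are not covering are handled by Lemma~\ref{lem:cs}(b). A relevant covering subgraph lies in $H_0$ or in some $G_F$. If it has an induced matching of size $2^r$, then Lemma~\ref{lem:cs}(c) bounds its density by $t(B_2,U)\le\Gamma_G(U)$. Otherwise it is isomorphic to a subgraph of some $G_F$, and $\Gamma_{G_F}\le\Gamma_G$.
\end{proof}

For example, the Fano plane and the $3$-graph with three edges on four vertices are both induced subgraphs of connected common $3$-graphs.

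\begin{corollary}
For all $r,k,\ell\ge2$ there is a connected strictly $k$-common $r$-graph with chromatic number $\ell$.
\end{corollary}

\begin{proof}
Erd\H os and Hajnal~\cite{EH} proved that there are $r$-graphs with arbitrarily large chromatic number and no Berge cycles of length two or three. Deleting vertices, we obtain such an $H_0$ with chromatic number exactly $\ell$.

A covering subgraph with two or more edges contains an edge $e$ and a vertex outside $e$. The edges joining this vertex to two vertices of $e$ would create one of the excluded cycles. So $H_0$ has no such subgraph, and is tame by Lemma~\ref{lem:cs}(b). Apply the construction of Section~3 with $G=H_0$. Each $D_S$, as well as $S_0$ and $B_n$, is $2$-colorable, and the pieces are joined in a tree-like way. Hence $H_n$ has chromatic number $\ell$.
\end{proof}

We turn to obstructions. For $r=2$, the next theorem recovers the results of~\cite{JST,CY} quoted in the introduction.

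\begin{theorem}\label{thm:obs}
Let $F$ be a relevant covering $r$-graph. If $e(F)\le4$, or if $r=2$, then $F$ is not admissible.
\end{theorem}

\begin{proof}
Let $V(F)=[v]$, let $e_1,\dots,e_m$ be the edges, and let $q>4^{m+1}$ be a prime. For $i,j\in e_s$, possibly with $i=j$, define
\[
w_s(i,j)=4^s\Big/\sum_{s':\,i,j\in e_{s'}}4^{s'}\ \in\mathbb F_q .
\]
Since $F$ is covering, $\sum_{s:\,i,j\in e_s}w_s(i,j)=1$ for all $i,j\in[v]$.

Let $X=[v]\times\mathbb F_q^2$ with the uniform measure. On an $r$-tuple of points $(i,y_i,z_i)$, $i\in e_s$, put
\[
U=\cos\Big(\frac{2\pi}q\sum_{i,j\in e_s}w_s(i,j)\,y_iz_j\Big).
\]
Put $U=0$ on tuples whose first coordinates do not form an edge. Write each cosine as an average of two characters. For any $r$-graph $F'$, this expresses $t(F',U)$ as an average over maps $\phi\colon V(F')\to[v]$ and signs $\epsilon_e=\pm1$, $e\in E(F')$. A term is $0$ if $\phi$ is not a homomorphism to $F$. Otherwise it is $q^{-\operatorname{rank}M}$, where $M$ is the symmetric matrix
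\[
M(a,b)=\sum_{e\ni a,b}\epsilon_e\,w_{s(e)}(\phi(a),\phi(b)),\qquad\phi(e)=e_{s(e)}.
\]
For $F'=F$, the identity map with all signs positive gives the all-ones matrix. Hence $t(F,U)\ge v^{-v}2^{-m}/q$.

Next we show that $\gamma_S(U)\le q^{-2}$ for every star $S$ with $|S|\le3$, and for every star if $r=2$. Take $F'=D_S$, with centers $a$ and $a'$, and suppose that some $M$ has rank at most one. As $M$ is symmetric and $M(a,a')=0$, the row of one center, say $a$, vanishes.

For a non-center vertex $b$, the entry $M(a,b)$ is a nonzero multiple of $\sum_sn_s4^s$. Here $n_s$ is the sum of the signs of the edges $e\ni a,b$ with $s(e)=s$. Since $|n_s|\le3$, all $n_s$ must vanish. For $r=2$ this is impossible, as exactly one edge contains $a$ and $b$. In general, consider the edges at $a$ with a given value of $s(e)$ that occurs. Every vertex other than $a$ lies in an even number of them. Counting the vertices above a fixed element of $e_s\setminus\{\phi(a)\}$ shows that the number of these edges is even, so there are two. They then have the same vertices, a contradiction.

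Now let $G$ be any $r$-graph containing $F$. If $r=2$, then $\Gamma_G(U)=O(q^{-2})$. If $m\le4$, put $\varepsilon=q^{-1/3}$; then
\[
\Gamma_G(\varepsilon U)=O(\varepsilon^2q^{-2}+\varepsilon^8)=O(q^{-8/3}),\qquad t(F,\varepsilon U)\ge v^{-v}2^{-m}q^{-7/3}.
\]
In both cases, letting $q\to\infty$ shows that $G$ is not tame.
\end{proof}

For $r=2$, Theorems~\ref{thm:critical} and~\ref{thm:obs} say that admissibility means $K_4$-freeness if $k=2$, and triangle-freeness if $k\ge3$. In higher uniformity they give the following. An $r$-graph is \emph{linear} if any two edges share at most one vertex.

\begin{corollary}\label{cor:classes}
Let $r\ge3$ and $k\ge2$.
\begin{enumerate}
\item[(a)] In a $k$-common $r$-graph, no $r+1$ vertices span four edges. Hence almost no $r$-graph is $k$-common.
\item[(b)] The $r$-graph formed by the $r$-cliques of a graph is admissible if and only if the graph is $K_{r+1}$-free.
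\item[(c)] There is a finite family of Steiner systems such that a linear $r$-graph is admissible if and only if it contains no member of the family.
\end{enumerate}
\end{corollary}

\begin{proof}
Any four edges on $r+1$ vertices form a covering $r$-graph, because a pair of vertices fails to lie in at most two of them. With Theorem~\ref{thm:obs}, this gives (a) and the necessity in (b). For the sufficiency in (b), note that the vertices of a covering subgraph with two or more edges form a clique of order at least $r+1$ in the graph.

For (c), a covering linear $r$-graph is a Steiner system. By Theorem~\ref{thm:critical}, it suffices to show that every large Steiner system has an induced matching of size $2^r$. Suppose that a smaller induced matching with union $Y$ has been chosen. Call a vertex blocked if it lies in an edge that meets $Y$ at least twice. The number of blocked vertices is bounded in terms of $r$, so in a large system some edge $e$ avoids them. Any other edge inside $Y\cup e$ that meets $e$ has at most one vertex in $Y$. It therefore has at least $r-1\ge2$ vertices in $e$, contrary to linearity. So $e$ extends the induced matching.
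\end{proof}

Doyen~\cite{Do} constructed Steiner triple systems with no nontrivial proper subsystem, of every order $v\equiv1,3\pmod6$. For large $v$ they have no critical subgraph, and so are admissible for every $k$. When $v\equiv1\pmod{12}$, they are covering and have an even number of edges. Thus the restriction $e(F)\le4$ in Theorem~\ref{thm:obs} cannot simply be dropped for $r=3$.

\section{Conclusion}

We have shown that, in every uniformity, lying in a $k$-common hypergraph is equivalent to lying in a tame one. This criterion is analytic, and for $r\ge3$ we have not converted it into a complete list of obstructions. It also says nothing about whether a given admissible hypergraph is itself common. In particular, it does not decide whether all bipartite graphs are common, which is a natural question after the counterexample to Sidorenko's conjecture~\cite{OAI}. Corollary~\ref{cor:classes}(c) suggests the following problem: for each $r\ge3$, are there only finitely many minimal $r$-graphs that lie in no common $r$-graph?

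\end{document}
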